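\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\arn}{\mathfrak a}
\DeclareMathOperator{\BX}{BX}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\rk}{rk}

\title{Optimal Bounds in the Arnold Conjecture over Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

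\begin{document}

\begin{abstract}
Bai and Xu bounded the number of $1$-periodic orbits of a nondegenerate Hamiltonian from below in terms of cyclically graded integral homology. We strengthen their inequality, for all closed symplectic manifolds, by using local systems chosen separately in each degree. On a simply connected manifold of dimension at least six, we prove that their bound is the exact minimum whenever the spheres of Chern number zero have a dense group of areas. Some condition on the areas is necessary: a further inequality shows that on simply connected projective manifolds the minimum can exceed their bound by an arbitrarily large amount.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$. A Hamiltonian $H\colon S^1\times M\to\R$ has vector field given by $\omega(X_{H},\cdot)=dH$ and flow $\phi_H^\tau$. It is \emph{nondegenerate} if $1$ is not an eigenvalue of $d\phi^1_H$ at any fixed point. Write $\Per(H)$ for the set of contractible $1$-periodic orbits, and put
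\[
\arn(M,\omega):=\min\{\#\Per(H)\mid H\text{ nondegenerate}\}.
\]
The minimal Chern number $N\ge0$ is defined by $c_1(\pi_2(M))=N\Z$. We grade $\Per(H)$ by $\Z/2N$, using the Conley--Zehnder index shifted so as to match the grading of $H_*(M)$.

For $i\in\Z/2N$, let $b_i^{(2N)}$ be the rank of $H_i^{(2N)}(M):=\bigoplus_{j\equiv i}H_j(M;\Z)$, and let $\tau_i^{(2N)}$ be the least number of generators of its torsion subgroup. Let $b_j$ be the rational Betti numbers of $M$ and $b(M)$ their sum. The main theorem of Bai--Xu \cite{BX22} is the inequality
\begin{equation}\label{eq:BX}
\arn(M,\omega)\ \ge\ \BX(M,\omega):=b(M)+2\sum_{i\in\Z/2N}\tau_i^{(2N)}.
\end{equation}

Our first result enlarges the torsion terms. For a nonzero local system $V$ of finite-dimensional $\F_p$-vector spaces on $M$, set
\[
q_j(V):=\sum_{k\le j}(-1)^{j-k}\Big(\frac{\dim H_k(M;V)}{\dim V}-b_k\Big),
\qquad
\sigma_i^{(2N)}:=\max_{p,\,V}\Big\lceil\,\sum_{j\equiv i}q_j(V)\Big\rceil .
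\]
For the trivial system $\F_p$, the number $q_j$ counts the cyclic $p$-primary summands of $H_j(M;\Z)$. Hence $\sigma_i^{(2N)}\ge\tau_i^{(2N)}$, with equality if $M$ is simply connected.

\begin{thma}\label{thm:A}
On any closed connected symplectic manifold, a nondegenerate Hamiltonian has at least $b_i^{(2N)}+\sigma_i^{(2N)}+\sigma_{i-1}^{(2N)}$ contractible $1$-periodic orbits of degree $i$. In particular,
\[
\arn(M,\omega)\ \ge\ b(M)+2\sum_{i\in\Z/2N}\sigma_i^{(2N)}.
\]
\end{thma}

The gain over \eqref{eq:BX} can be arbitrarily large, even when $H_*(M;\Z)$ is torsion free (Appendix \ref{app:A5}). Our second and principal result determines $\arn(M,\omega)$ in the simply connected case, for generic $\omega$. We write $\ker c_1$ for the kernel of $c_1\colon\pi_2(M)\to\Z$.

\begin{thma}\label{thm:B}
Let $M$ be simply connected of dimension at least $6$. If $\omega(\ker c_1)$ is dense in $\R$, then
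\[
\arn(M,\omega)=\BX(M,\omega).
\]
If $b_2\ge3$, this equality holds on an open dense subset of the space of symplectic forms on $M$.
\end{thma}

\begin{cor}\label{cor:eight}
There is a simply connected closed K\"ahler manifold of real dimension $8$ on which some nondegenerate Hamiltonian diffeomorphism has fewer fixed points than any Morse function has critical points.
\end{cor}

For special symplectic forms, \eqref{eq:BX} can be improved even when $M$ is simply connected. For a prime $p$, let $S_p\subset\Z/2N$ be the set of residues of the degrees in which
\[
H^{\rm odd}(M;\F_p)\big/\big(H^{{\rm even},>0}(M;\F_p)\cup H^{\rm odd}(M;\F_p)\big)
\]
is nonzero. The denominator is the span of the indicated cup products.

\begin{thma}\label{thm:C}
\begin{enumerate}
\item Suppose that $N>0$, that $\omega=-\lambda c_1$ on $\pi_2(M)$ with $\lambda>0$, and that some compatible almost complex structure has no nonconstant holomorphic spheres. If $S_{p_1},\dots,S_{p_m}$ are nonempty and pairwise disjoint, then
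\[
\arn(M,\omega)\ \ge\ \min_{1\le j\le m}\dim H_*(M;\F_{p_j})+2(m-1).
\]
\item For every $m\ge1$ there is a simply connected projective manifold $M$, of real dimension at least $6$ and with $b_2\ge3$, that has a K\"ahler form $\omega$ with $\arn(M,\omega)\ge\BX(M,\omega)+2(m-1)$.
\end{enumerate}
\end{thma}

Theorems \ref{thm:B} and \ref{thm:C} together show that $\arn(M,\omega)$ is not a deformation invariant. It can drop by an arbitrarily large amount under an arbitrarily small change of $\omega$.

Let us place these results among earlier ones. The history of the homological Arnold conjecture, from Conley--Zehnder and Floer \cite{Floer} to its proof over $\Q$, is recounted in \cite{BX22}. Abouzaid--Blumberg \cite{AB} proved it over finite fields. The integral version is due to Bai--Xu \cite{BX22}, with an independent approach by Rezchikov \cite{Rez}, and the underlying Floer theory was completed in \cite{BX26}. For weakly monotone manifolds, Ono--Pajitnov \cite{OP} used Floer complexes of coverings to obtain bounds involving the fundamental group and local coefficients. Theorem \ref{thm:A} builds on their idea and has no monotonicity assumption. For symplectically aspherical manifolds, the stable Morse number is a lower bound by \cite{DG}.

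The strong forms of the conjecture were disproved in 2026. Preprints of OpenAI give nondegenerate counterexamples to the Morse number bound in dimension $12$ \cite{O1} and simply connected ones in dimension $22$ \cite{O2}. They also give one manifold, of dimension $3332$, on which \eqref{eq:BX} is attained and lies below the Morse number \cite{O3}. Theorem \ref{thm:B} shows that attaining \eqref{eq:BX} is the generic behaviour when $\pi_1(M)=1$, $n\ge3$ and $b_2\ge3$.

The work closest to our construction is that of Jiao--Yuan \cite{JY}. They allow degenerate fixed points, and reduce their number to one or two when some sphere of Chern number zero has small positive area. Three ideas used below appear in their paper: matching actions with periods of spheres, compensating a change of index by a Chern number, and moving an arc across a disc of area zero. Joining fixed points by invariant arcs goes back to Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}. What is new here is control of the local topology of the merged fixed set, which allows us to resolve it into the least possible number of nondegenerate points.

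\subsection{Proof strategy}

Theorem \ref{thm:A} is a strong Morse inequality. The usual proof by alternating sums fails for a cyclically graded complex, which has no lowest degree to start from. We use instead Swan's theorem on projective modules over integral group rings. For Theorem \ref{thm:C}, we order the orbits so that cap products move strictly downwards for all primes at once. Different primes then require different orbits near the bottom of the order.

Theorem \ref{thm:B} is proved by a construction in two steps. Both concern \emph{prepared} Hamiltonian diffeomorphisms (Definition \ref{defn:prepared}). The fixed set of such a map consists of nondegenerate points and of domains $D_0,\dots,D_l$ called \emph{blocks}. Each block $D$ has a local homology $H_*[D]$. For a finitely generated $\Z$-graded abelian group $A_*$, let $\mu(A_*)$ be its rank plus twice the sum over $j$ of the least number of generators of $\Tors A_j$.

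The first step moves all the torsion into one period of the grading.

\begin{thm}\label{thm:prepare}
Let $M$ be simply connected with $1\le N\le n-3$. There is a prepared Hamiltonian diffeomorphism with $\sum_{|j-n|>N}b_j$ nondegenerate fixed points such that $A_*=\bigoplus_iH_*[D_i]$ has rank $\sum_{|j-n|\le N}b_j$ and
\[
\Tors A_j\cong\begin{cases}\Tors H_j^{(2N)}(M),& n-N\le j<n+N,\\ 0,&\text{otherwise.}\end{cases}
\]
\end{thm}

The second step joins the blocks into one and resolves it.

\begin{thm}\label{thm:merge}
Suppose that $n\ge3$ and that $\omega(\ker c_1)$ is dense. If there is a prepared Hamiltonian diffeomorphism with $\nu$ nondegenerate fixed points and blocks $D_0,\dots,D_l$, then there is a nondegenerate one with exactly $\nu+\mu(\bigoplus_iH_*[D_i])$ fixed points.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:BX}, it is enough to find a nondegenerate Hamiltonian diffeomorphism with $\BX(M,\omega)$ fixed points. If $1\le N\le n-3$, Theorems \ref{thm:prepare} and \ref{thm:merge} provide one. Otherwise $N=0$ or $N\ge n-2$. The torsion of $H_*(M;\Z)$ lies in degrees $2,\dots,2n-3$, and these are then distinct modulo $2N$. So $\BX(M,\omega)=\mu(H_*(M;\Z))$, and we take a small multiple of a minimal Morse function (Theorem \ref{thm:smale}).

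The equality is an open condition on $\omega$, because $\BX$ is locally constant and the number of fixed points of a nondegenerate Hamiltonian is stable. If $b_2\ge3$, then $\ker c_1$ has rank at least $2$. So $\omega(\ker c_1)$ is dense whenever $[\omega]$ avoids a countable union of hyperplanes.
\end{proof}

\subsection{Discussions}

Theorem \ref{thm:A} relies on the integral Floer theory of \cite{BX22,BX26}. Besides the statement recalled as Theorem \ref{thm:BX26}, it uses one feature of that construction, namely that it pulls back to finite coverings (Lemma \ref{lem:cover}). Theorems \ref{thm:prepare}, \ref{thm:merge} and \ref{thm:C} use no virtual techniques.

We do not determine $\arn(M,\omega)$ in dimension four, or in general when $\omega(\ker c_1)$ is discrete. Nor do we claim that Theorem \ref{thm:A} is optimal when $\pi_1(M)\neq1$.

\subsection{Outline}
\begin{itemize}
\item Section \ref{sec:recap} recalls the integral Floer complex and lifts it to finite coverings.
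\item Section \ref{sec:lower} proves Theorem \ref{thm:A} and Theorem \ref{thm:C}(1).
\item Section \ref{sec:blocks} introduces blocks and proves Theorem \ref{thm:prepare}.
\item Section \ref{sec:merge} proves Theorem \ref{thm:merge}.
\item Appendix \ref{app} contains the examples, including Corollary \ref{cor:eight} and Theorem \ref{thm:C}(2).
\end{itemize}

\section{Recap of integral Floer theory and finite coverings}\label{sec:recap}

Let $\Pi_0=\ker c_1/(\ker c_1\cap\ker\omega)$. Let $R$ be its integral Novikov ring, which consists of the sums $\sum a_kT^{A_k}$ with $a_k\in\Z$, $A_k\in\Pi_0$, and only finitely many terms below any given area. Since $\omega$ is injective on $\Pi_0$, the ring $R$ is a principal ideal domain of characteristic zero, and $R/pR$ is a field for each prime $p$ \cite[Section 4]{HS}.

The Floer complex of \cite{BX26} is generated by capped orbits and is $\Z$-graded. Each graded piece is free over $R$. If $N>0$, we fix a sphere of Chern number $N$ and identify degrees $j$ and $j+2N$ by recapping. With this convention, the result we need is the following.

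\begin{thm}[{\cite[Theorems A, E, F]{BX26}}]\label{thm:BX26}
Let $H$ be nondegenerate, and let $CM$ be the Morse complex of a Morse--Smale pair, graded modulo $2N$. After auxiliary choices, there are a $\Z/2N$-graded complex $CF(H)$ of free $R$-modules with basis $\Per(H)$ and an $R$-linear chain map $\Psi\colon CM\otimes R\to CF(H)$ of degree zero. The map $\Psi$ induces an isomorphism on homology.
\end{thm}

\begin{lemma}\label{lem:cover}
Let $\widetilde M\to M$ be a finite regular covering with group $G$. Let $C$ be the lifted Morse complex, tensored with $R$ and graded modulo $2N$. There are a $\Z/2N$-graded complex $F$ of free $R[G]$-modules with basis $\Per(H)$ and an $R[G]$-linear chain map $\Psi\colon C\to F$ such that $\Psi\otimes_{R[K]}R$ is a quasi-isomorphism for every subgroup $K\subset G$.
\end{lemma}

\begin{proof}
All the manifolds $\widetilde M/K$ have the same $\pi_2$, $N$ and $R$. Their contractible orbits are the lifts of the elements of $\Per(H)$. Make the choices of Theorem \ref{thm:BX26} on $M$, and pull the geometric data back to $\widetilde M/K$.

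The differential and $\Psi$ count zeros of perturbed sections on global Kuranishi charts; see \cite[Sections 5--7]{BX22}. A point of a chart is a map from a genus zero curve, asymptotic to capped orbits, together with data on its domain. In the case of $\Psi$ a gradient half-line is attached. Once capped, the domain is simply connected. So the configuration lifts uniquely when a lift of its input is given. The resulting lift of the output is locally constant on the chart, is invariant under the symmetry group of the chart, and is compatible with breaking.

It follows that each chart for $\widetilde M/K$ is an open and closed subset of a chart for $M$, compatibly with the boundary strata. We restrict to it the collars, stabilizations, smoothings, normal complex structures, orientations and perturbations chosen for $M$. The zeros counted for $\widetilde M/K$ are then the lifts of those counted for $M$, with the same signs.

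For $K=1$ this gives the complex $F$ and an equivariant map $\Psi$. For general $K$ it gives their $K$-coinvariants. Now apply Theorem \ref{thm:BX26} to $\widetilde M/K$.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

\subsection{Ranks of the Floer differential}

\begin{thm}[Swan \cite{Swan}; see {\cite[Theorem 32.11]{CR}}]\label{thm:swan}
Let $G$ be a finite group, and let $R$ be a Dedekind domain of characteristic zero in which no prime divisor of $|G|$ is invertible. Then every finitely generated projective $R[G]$-module $P$ is locally free. In particular, there is an integer $\rho$ such that $P\otimes_R\Bbbk\cong\Bbbk[G]^\rho$ whenever $\Bbbk$ is the fraction field or a residue field of $R$.
\end{thm}

An acyclic periodic complex of free $R[G]$-modules need not be contractible, as the periodic resolution of a cyclic group shows. This is why Lemma \ref{lem:cover} involves all subgroups.

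\begin{lemma}\label{lem:cone}
Let $E$ be the mapping cone of the map $\Psi$ in Lemma \ref{lem:cover}. Then its modules of cycles $Z_i$ are projective over $R[G]$, and $E$ is contractible.
\end{lemma}

\begin{proof}
Let $\Bbbk$ be a residue field of $R$. Let $K$ be a Sylow $p$-subgroup of $G$ if $\Bbbk$ has characteristic $p>0$, and let $K=1$ otherwise. The complexes $E$ and $E\otimes_{R[K]}R$ are acyclic and free over the principal ideal domain $R$. So they split over $R$ and remain acyclic after tensoring with $\Bbbk$. Hence
\[
\cdots\to E_{i+2}\otimes\Bbbk\to E_{i+1}\otimes\Bbbk\to Z_i\otimes\Bbbk\to0
\]
is a free resolution, and it gives $\operatorname{Tor}_1^{\Bbbk[K]}(Z_i\otimes\Bbbk,\Bbbk)=0$. Since $\Bbbk[K]$ is local, $Z_i\otimes\Bbbk$ is free over it. Since $[G:K]$ is invertible in $\Bbbk$, it is projective over $\Bbbk[G]$.

An $R[G]$-lattice whose reductions modulo all maximal ideals of $R$ are projective is itself projective; see \cite[Section 30]{CR}. Thus $Z_i$ is projective, and the sequences $0\to Z_{i+1}\to E_{i+1}\to Z_i\to0$ split.
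\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The Morse inequalities bound $q_j(V)$ uniformly in $V$, so each $\sigma_i^{(2N)}$ is attained. Only finitely many local systems are needed for this, and each has finite monodromy. Choose a finite regular covering that trivializes all of them, and apply Lemma \ref{lem:cover}.

We use two kinds of coefficient modules $W$. The first is the fraction field of $R$ with trivial action. The second is $V\otimes_{\F_p}R/pR$, for one of the chosen systems $V$. For a map $d$ of free $R[G]$-modules, put
\[
\rk_Wd=\operatorname{rank}(d\otimes_{R[G]}W)/\dim W,
\]
and write $\rk_0$ and $\rk_V$ in the two cases.

By Lemma \ref{lem:cone}, $d^E_{i+1}$ maps onto the projective direct summand $Z_i$. By Theorem \ref{thm:swan}, the number $\rk_Wd^E_{i+1}$ is therefore independent of $W$. The same lemma shows that $\Psi\otimes W$ is a quasi-isomorphism. So the image of $d^E_{i+1}\otimes W$ is an extension of the boundaries in $C_{i-1}\otimes W$ by the cycles in $F_i\otimes W$. Counting dimensions gives
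\[
\rk_Wd^E_{i+1}=\operatorname{rank}_{R[G]}C_i+\rk_Wd^F_{i+1}-\rk_Wd^C_{i+1}.
\]
Comparing the two kinds of coefficients, we obtain
\begin{equation}\label{eq:ranks}
\rk_0d^F_{i+1}-\rk_Vd^F_{i+1}=\rk_0d^C_{i+1}-\rk_Vd^C_{i+1}.
\end{equation}

Let $\partial$ be the differential of the $\Z$-graded lifted Morse complex, and let $c_k$ be the number of critical points of index $k$ on $M$. Then
\[
\sum_{k\le j}(-1)^{j-k}c_k=\rk_V\partial_{j+1}+\sum_{k\le j}(-1)^{j-k}\frac{\dim H_k(M;V)}{\dim V},
\]
and likewise with rational coefficients. Hence $\rk_0\partial_{j+1}-\rk_V\partial_{j+1}=q_j(V)$, and the right side of \eqref{eq:ranks} is $\sum_{j\equiv i}q_j(V)$. As $\rk_Vd^F_{i+1}\ge0$ and $\rk_0d^F_{i+1}$ is an integer, we get $\rk_0d^F_{i+1}\ge\sigma_i^{(2N)}$. The theorem follows from
\[
\operatorname{rank}_{R[G]}F_i=b_i^{(2N)}+\rk_0d^F_{i+1}+\rk_0d^F_i.\qedhere
\]
\end{proof}

\subsection{Ordering the periodic orbits}

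\begin{lemma}\label{lem:order}
Under the hypotheses on $(M,\omega)$ in Theorem \ref{thm:C}(1), let $H$ be nondegenerate. There is a total order on $\Per(H)$ such that the following holds for every prime $p$. The $\Z/2N$-graded $\F_p$-vector space with basis $\Per(H)$ has a differential with homology $H_*(M;\F_p)$, graded modulo $2N$. Moreover, cap product with any class of positive even degree is induced by a chain map that sends each orbit to a combination of strictly smaller orbits.
\end{lemma}

\begin{proof}
Recapping by a sphere $A$ changes the action $\mathcal A_H$ by $-\omega(A)=\lambda c_1(A)$ and the degree by $-2c_1(A)$. So
\[
\widehat{\mathcal A}=\mathcal A_H+\tfrac\lambda2\deg
\]
is a function on $\Per(H)$. It is a version of the augmented action of Ginzburg--G\"urel \cite{GG}. Order $\Per(H)$ by $\widehat{\mathcal A}$, breaking ties arbitrarily.

We use the classical Floer complex, its cap action, and the PSS isomorphism, which identifies that action with the quantum cap product; see \cite{Floer,PSS} and \cite[Chapter 12]{MS}. Semipositivity is needed in those constructions only to control sphere bubbles, and here there are none. Indeed, only finitely many values of the index occur in the moduli spaces involved. Since $\omega=-\lambda c_1$ on spheres, their energies are uniformly bounded. By Gromov compactness, no almost complex structure close to the given one has a nonconstant sphere below this bound. We choose all generic almost complex structures this close. The constructions then apply over $\F_p$, and the quantum cap product is the ordinary one.

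Identifying the cappings of each orbit gives the required complex. The cap action of a class of degree $2j>0$ counts Floer cylinders with a point constraint. It does not raise the action, and it lowers the degree by $2j$. So it lowers $\widehat{\mathcal A}$ by at least $\lambda j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(1)]
Define the level of a nonzero homogeneous class to be the least orbit $x$ such that the class has a representative supported on orbits $\le x$. For each $j$, let $a_j$ be a nonzero homogeneous class of odd degree over $\F_{p_j}$ whose level $x_j$ is least. The orbit $x_j$ has the same degree as $a_j$.

By Lemma \ref{lem:order} and minimality, $u\cap a_j=0$ for all $u$ of positive even degree. So $a_j$ defines a nonzero functional on the quotient in the definition of $S_{p_j}$. Hence $\deg x_j\in S_{p_j}$, and $x_1,\dots,x_m$ are distinct. Say $x_m$ is the largest.

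Over $\F_{p_m}$, every odd cycle supported on orbits $<x_m$ is a boundary. So there are at least $\dim H_{\rm odd}(M;\F_{p_m})$ odd orbits $\ge x_m$. The orbits $x_1,\dots,x_{m-1}$ give $m-1$ more. The number of even orbits minus the number of odd ones is $\chi(M)$. Therefore $\#\Per(H)\ge\dim H_*(M;\F_{p_m})+2(m-1)$.
\end{proof}

\section{Construction of blocks}\label{sec:blocks}

From now on homology has integer coefficients, and simply connected spaces are nonempty and connected. We use Darboux coordinates $(t,s,u)\in\R\times\R\times\R^{2n-2}$ with form $dt\wedge ds+\omega_u$, so that $\dot t=\partial_sh$ along the flow of a function $h$. We write $v=(s,u)$.

\subsection{Preliminaries}

Two elementary facts will be used repeatedly.

\smallskip\noindent\emph{Slow orbits.} Let $x$ be a $1$-periodic orbit of an autonomous function $h$ that lies in a Darboux chart, with $|\operatorname{Hess}h|<2\pi$ along it. Then $x$ is constant, by Wirtinger's inequality applied to $\dot x$. This is Yorke's estimate \cite{Yorke}. In particular, for $f\colon M\to\R$ and small $\eps>0$, the fixed points of $\phi^1_{\eps f}$ are the critical points of $f$. Nondegenerate critical points give nondegenerate fixed points.

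\smallskip\noindent\emph{Replacement.} Let $h$ be defined near a compact set $K$ that is invariant under its flow. Suppose that a Hamiltonian diffeomorphism $\phi$ equals $\phi_h^1$ on a compact neighborhood $O$ of $K$. If $\tilde h-h$ is supported close enough to $K$, then $(\phi_h^\tau)^{-1}\phi^\tau_{\tilde h}$ is a Hamiltonian isotopy supported in the interior of $O$. The Hamiltonian diffeomorphism $\phi\,(\phi^1_h)^{-1}\phi^1_{\tilde h}$ equals $\phi^1_{\tilde h}$ on $O$ and $\phi$ outside $O$. We say that it is obtained by \emph{replacing} $h$ by $\tilde h$.

\begin{defn}\label{defn:block}
A \emph{block} of a function $h$ is a compact submanifold $D$ of codimension zero with a two-sided collar of $\partial D$, having coordinates $(r,\sigma)\in(-r_0,r_0)\times\partial D$ in which $D=\{r\le0\}$. We require the following.
\begin{enumerate}
\item After subtracting a constant, $h=0$ on $D$ and $h=\rho(r)\gamma(\sigma)$ on the collar. Here $\rho=0$ for $r\le0$, $\rho'>0$ for $r>0$, and $0$ is a regular value of $\gamma\colon\partial D\to\R$.
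\item The spaces $D$, $P^-=\{\gamma\le0\}$ and $P^+=\{\gamma\ge0\}$ are simply connected.
\end{enumerate}
We put $H_*[D]=H_*(D,P^-)$. At a zero of $\gamma$, complete $\gamma$ to centered coordinates $(\gamma,u)$ on $\partial D$. The chart $(t,s,u)=(r,\gamma,u)$ is an \emph{outgoing port} if it is a Darboux chart. The chart $(t,s,u)=(1-r,\gamma,u)$ is an \emph{incoming port} if it is a Darboux chart.
\end{defn}

A port of either kind can be created at any zero of $\gamma$, by composing $h$ with a diffeomorphism supported near that point. The orientation is corrected by reflecting one of the coordinates $u$.

Blocks arise by \emph{flattening}. Suppose that $dh\ne0$ along $\partial D$, and that a vector field $Y$ pointing out of $D$ satisfies $Yh=h$ near $\partial D$. In the collar given by the flow of $Y$ we have $h=e^r\gamma$, and $0$ is a regular value of $\gamma$. Multiply $h$ by a function that vanishes exactly on $D$, is a nondecreasing function of $r$ on the collar, and equals $1$ beyond a thin collar. Then condition (1) holds, and no critical points are created outside $D$.

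\begin{defn}\label{defn:prepared}
Let $\phi$ be the end of a Hamiltonian isotopy $\phi_\tau$. We call $\phi$ \emph{prepared} if $\Fix\phi$ is a disjoint union of finitely many nondegenerate fixed points and of domains $D_0,\dots,D_l$, subject to the following conditions.
\begin{enumerate}
\item Near $D_i$, the map $\phi$ is the time-one map of a function having $D_i$ as a block. Each $D_i$ with $i\ge1$ has an outgoing port, and $D_0$ has $l$ incoming ports at distinct points.
\item For a symplectic frame $\xi$ at a point of any $D_i$, the loop $\tau\mapsto d\phi_\tau(\xi)$ is contractible in the symplectic frame bundle $\Fr(M)$.
\item The open set $\Omega=M\setminus\Fix\phi$ is connected, and $\pi_2(M,\Omega)=0$.
\end{enumerate}
\end{defn}

By connectedness, it suffices to check (2) for one frame in each block.

\begin{thm}[Smale \cite{Smale}; see also \cite{Sharko}]\label{thm:smale}
A closed simply connected manifold $W$ of dimension at least $6$ has a Morse function with $\mu(H_*(W))$ critical points. Let $W$ instead be a cobordism of dimension at least $6$ from $V_-$ to $V_+$, with $W$ and $V_\pm$ simply connected. Then it has a Morse function, standard near the boundary, with $\mu(H_*(W,V_-))$ critical points.
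\end{thm}

We allow $V_\pm$ to have boundary, provided that the side of $W$ is a product. The handle moves in the proof take place in the interior and do not involve the side.

\begin{lemma}\label{lem:resolve}
Let $D$ be compact of dimension at least $6$. Let $\Theta=e^r\gamma$ on a collar of $\partial D$, where $0$ is a regular value of $\gamma$. If $D$ and $P^\pm$ are simply connected, then the germ of $\Theta$ along $\partial D$ extends to a Morse function on $D$ with $\mu(H_*(D,P^-))$ critical points.
\end{lemma}

\begin{proof}
Choose $\eps>0$ such that $[-\eps,\eps]$ consists of regular values of $\gamma$. On the collar put $\Theta_1=\kappa(r)\gamma$, where $\kappa,\kappa'>0$ and $\kappa=e^r$ near $r=0$. Take $\kappa$ so small at the inner end that $|\Theta_1|<\eps$ there. Extend $\Theta_1$ over the rest of $D$ with $|\Theta_1|<\eps$.

The set $W=\{|\Theta_1|\le\eps\}$ contains all critical points in its interior. It is a cobordism with product side $\{|\gamma|\le\eps\}$. Its ends project diffeomorphically onto $\{\gamma\le-\eps\}\cong P^-$ and $\{\gamma\ge\eps\}\cong P^+$, and $(W,V_-)\simeq(D,P^-)$. Apply Theorem \ref{thm:smale} to $W$.
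\end{proof}

\subsection{Moore points}

Fix integers $q\ge2$, $k\ge2$ and $c\ge1$ with $k+2c\le2n-4$. A simplicial $2$-complex homotopy equivalent to $S^1\cup_qe^2$ embeds in $S^5$. Suspending it gives a $k$-dimensional polyhedron
\[
L\subset S^{k+3}\subset S^{2n-2c-1},\qquad L\simeq S^{k-1}\cup_qe^k .
\]
It has codimension at least $3$, so its complement is simply connected. Choose a Morse function $\theta$ on $S^{2n-2c-1}$, with $0$ as a regular value, such that $\{\theta\le0\}$ is a regular neighborhood of $L$ and contains only critical points of index at most $k$. For $(w,z)\in\R^{2n-2c}\times\C^c$, put
\[
g(w)=e^{-1/|w|^2}\theta(w/|w|),\qquad h_\pm(w,z)=g(w)\pm|z|^2 .
\]
The only critical point of $h_\pm$ is the origin. The vector field
\begin{equation}\label{eq:Y}
Y=\tfrac12|w|^2\,w\cdot\partial_w+\tfrac12\,z\cdot\partial_z
\end{equation}
satisfies $Yh_\pm=h_\pm$ and points out of every round ball centered at the origin. A \emph{Moore point} of a function is a critical point near which, in some chart, the function is $h_+$ or $-h_+$ up to a constant.

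\begin{lemma}\label{lem:link}
Flattening $h_-$ on a round ball gives a block whose homology is $\Z/q$ in degree $k+2c$. For $-h_-$, the homology is $\Z/q$ in degree $2n-1-k-2c$.
\end{lemma}

\begin{proof}
The flow of $Y$ shows that $P^\pm\simeq\{\pm h_->0\}$. The set $\{h_->0\}$ retracts onto $\{g>0\}\simeq S^{2n-2c-1}\setminus L$. The set $\{h_-<0\}$ is the union of $\{g<0\}\simeq L$ and $\{z\ne0,\ g<|z|^2\}\simeq S^{2c-1}$, and these meet in $\{g<0,\ z\neq0\}\simeq L\times S^{2c-1}$. So it is homotopy equivalent to the join $L*S^{2c-1}=\Sigma^{2c}L$. Both $P^\pm$ are therefore simply connected. The first degree is read off from $\Sigma^{2c}L$, and the second follows from Alexander duality.
\end{proof}

\begin{lemma}\label{lem:attach}
Let $W$ be a compact simply connected $2n$-manifold with simply connected boundary $V$. Suppose that $H_j(W,V)=0$ for $j<k$, where $2\le k\le n-2$. Let $Z$ be a nonzero cyclic direct summand of $H_k(W,V)$. Then there is a cobordism $E\subset W$ from $V$ to a hypersurface $V'$ with the following properties.
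\begin{enumerate}
\item The map $H_*(E,V)\to H_*(W,V)$ is injective with image $Z$.
\item $E$ is built on $V$ from handles of index at most $k+1$.
\item $V'$ and the closure of $W\setminus E$ are simply connected.
\item $E$ carries a function, standard near $V$ and $V'$, with exactly one critical point. This point is nondegenerate if $Z$ is infinite. Otherwise it has the form $h_+$, with $q=|Z|$ and any prescribed $c\ge1$ such that $k+2c\le2n-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $Z$ is finite. For small $\eps>0$, the set
\[
B=\{|w|\le1,\ |h_+|\le\eps\}
\]
is a compact cobordism with product side $B\cap\{|w|=1\}$. It is contractible, by the backward flow of $Y$. Radial projection in $w$ identifies its lower end $B_-$ with
\[
\{e^{-1}\theta+|z|^2\le-\eps\}\subset S^{2n-2c-1}\times\C^c.
\]
So $B_-\simeq L$, and $B_-$ has handles of index at most $k$.

We claim that $B$ is built on $B_-$ from handles of index at most $k+1$. Replace $h_+$ by $h_+-\delta\beta(|w|)$, where $\beta'\le0$, $\beta(r)=1-r^2$ near $0$, and $\beta=0$ near $1$. For small $\delta>0$ this does not change the diffeomorphism type of $B$. The origin becomes a nondegenerate minimum. At any other critical point, $w/|w|$ is a critical point of $\theta$ with negative value. So the Hessian there is positive definite on a subspace of codimension at most $k+1$. A small Morse perturbation proves the claim.

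By the relative Hurewicz theorem, a generator of $Z$ is represented by an element of order $q$ in $\pi_k(W,V)$. The pair $(B,B_-)$ is homotopy equivalent to the cone on $L$ relative to $L$. So this element extends to a map $(B,B_-)\to(W,V)$ that takes $H_k(B,B_-)=\Z/q$ isomorphically onto $Z$. As $B$ is contractible, the map is covered by a fiberwise isomorphism $TB\to TW$. As $k<2n-1$, we may arrange that it takes $TB_-$ to $TV$ and the inward normal to the inward normal.

We use the equidimensional immersion theorem \cite{Phillips}. It says that over handles of less than top index, a fiberwise isomorphism of tangent bundles is homotopic to the differential of an immersion, relative to the part on which the handles are built. We obtain an immersion $B_-\to V$. Since $2k<2n-1$, general position makes it injective on the cores of the handles. Shrinking $B_-$ towards the cores makes it an embedding. Use this embedding to form
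\[
E=\big((V\setminus\operatorname{int}B_-)\times[-\eps,\eps]\big)\cup B,
\]
glued along the side of $B$. It satisfies (2) and (4).

The manifold $E$ retracts onto $V\cup B$, so the bundle map extends to $TE\to TW$, standard along $V$. Since $2(k+1)<2n$, the same argument deforms it to an embedding $E\to W$ relative to $V$. This gives (1).

Since $E\simeq V\cup_{B_-}B$, it is simply connected. It is built on $V'$ from handles of index at least $2n-k-1\ge3$, so $V'$ is simply connected too. Van Kampen's theorem now gives (3).

If $Z$ is infinite, argue in the same way with $B$ the standard Morse model of index $k$ and $L=S^{k-1}$.
\end{proof}

\subsection{A function with one block}

Assume now that $M$ is simply connected and that $1\le N\le n-3$. We call the set of integers $\{n-N,\dots,n+N-1\}$ the \emph{window}. It contains one representative of each residue modulo $2N$, it lies in $[3,2n-4]$, and it is invariant under $j\mapsto2n-1-j$.

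Start with a ball around a nondegenerate minimum. For $k=2,\dots,n-N-1$ in turn, decompose $H_k(M)$ into cyclic groups, and apply Lemma \ref{lem:attach} to each of them in the complement of the part already built. For a finite summand, choose $c\in N\Z$ such that $k+2c$ lies in the window.

We obtain a simply connected domain $M_-$ with simply connected boundary $V_-$. The map $H_j(M_-)\to H_j(M)$ is an isomorphism for $j<n-N$, and $H_j(M_-)=0$ for all other $j$. The domain carries a function whose critical points are $\sum_{j<n-N}b_j$ nondegenerate points and one Moore point for each finite summand.

The handles of $M_-$ have index at most $n-1$. So $M_-$ can be isotoped to a disjoint copy $M_+$, with boundary $V_+$. Give $M_+$ the negative of the function on $M_-$. The region $W$ between $V_-$ and $V_+$ is simply connected, and
\begin{equation}\label{eq:middle}
H_j(W,V_-)\cong\begin{cases}H_j(M),& j\text{ in the window},\\ \Z^{b_{n+N}},& j=n+N,\\ 0,&\text{otherwise.}\end{cases}
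\end{equation}
To see this, note that duality identifies $H_j(M)\to H_j(M,M_-\cup W)$ with the restriction $H^{2n-j}(M)\to H^{2n-j}(M_+)$. By the universal coefficient theorem, this map is bijective for $j>n+N$. For $j=n+N$ it is surjective, with free kernel of rank $b_{n+N}$. For $j<n+N$ its target is zero. This computes $H_*(M_-\cup W)$, and \eqref{eq:middle} follows on dividing by $H_*(M_-)$.

Choose a tube $[-1,1]\times D^{2n-1}\subset W$ from $V_-$ to $V_+$. After adding constants, extend the two functions to a function $f$ on $M$ such that $W=f^{-1}[-1,1]$, the levels $V_\pm=f^{-1}(\pm1)$ are regular, and $f$ is the first coordinate on the tube. Let $x$ be the second coordinate. Let $\beta(x)$ be a radial bump function with maximum $\beta(0)=2$, whose radial derivative is negative where $0<\beta<2$. Extend it by zero to $W$, and put
\[
D_0=\{f^2+\beta\le1\}\subset W .
\]
Extend the coordinate field $\partial_f$ of the tube to a neighborhood of $V_\pm$, with $\partial_ff=1$. Let $\chi(x)$ be a cutoff equal to $1$ on the support of $\beta$. Then $Y_0=f\partial_f-\chi\,x\cdot\partial_x$ satisfies $Y_0f=f$ and points out of $D_0$. Flatten $f$ on $D_0$.

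The domain $D_0$ is $W$ with a neighborhood of an arc removed, and $P^\pm$ is $V_\pm$ with a ball removed. So $D_0$ is a block. By excision, $H_*[D_0]$ is given by \eqref{eq:middle}.

Finally, compose $f$ with a diffeomorphism so that the charts $(w,z)$ at the Moore points become Darboux charts, and so that $D_0$ has one incoming port for each Moore point.

\subsection{Proof of Theorem \ref{thm:prepare}}

Fix a nondecreasing function $\zeta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Write $x=(w,z)$ and
\[
h_{\delta,R}(x)=\big(\delta+(1-\delta)\zeta(|x|/R)\big)h_-(x),\qquad0<\delta,R<1 .
\]
Since $h_-$ vanishes to second order at $0$, the Hessians of these functions on the unit ball are bounded by a constant $C$ independent of $\delta$ and $R$. The origin is their only critical point. Indeed, $Yh_{\delta,R}\ne0$ where $h_-\ne0$, and $dh_{\delta,R}$ is a positive multiple of $dh_-$ where $h_-=0$.

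Choose $0<\eps<1$ such that $\eps C<2\pi$ for every Moore point, and such that the slow orbit estimate applies to $\phi=\phi^1_{\eps f}$. We modify $\phi$ near each Moore point in two steps. We describe the case of $h_+$. For $-h_+$, change the sign of every function.

\smallskip\noindent\emph{Step 1: from $h_+$ to $h_-$.} Put $y=|z|^2/2$, whose flow rotates $z$ with period $2\pi$. Replace $\eps h_+$ by
\[
h_1=\eps g(w)+2\eps y+(2\pi-4\eps)\chi(w)\beta(y).
\]
Here $\chi$ and $\beta$ have small supports, $0\le\chi\le1$, and $-\eps/2\pi\le\beta'\le1$. Near $0$ we have $\chi=1$ and $\beta(y)=y$.

The flow of $h_1$ preserves $y$, and $\eps\le\partial_yh_1\le2\pi-2\eps$. So in time one it rotates $z$ through an angle strictly between $0$ and $2\pi$. Hence every $1$-periodic orbit lies in $\{z=0\}$, where the flow has not changed. No fixed points are created.

Near the origin, $h_1=\eps h_-+2\pi y$, and the two terms commute. So the new diffeomorphism equals $\phi^1_{\eps h_-}$ there.

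\smallskip\noindent\emph{Step 2: flattening.} Take $R$ small. Flatten $h_-$ on the ball of radius $R/2$ and create an outgoing port. This gives a function $h_2$ that equals $h_-$ near $|x|=R$. Let $h_3$ equal $\delta h_2$ for $|x|\le R$ and $h_{\delta,R}$ for $|x|\ge R$. For small $\delta$, its Hessian is bounded by $C$. Replace $\eps h_-$ by $\eps h_3$. By the slow orbit estimate, the fixed set near the Moore point is now exactly the new block.

\smallskip
We check Definition \ref{defn:prepared}. Condition (1) holds by construction. On $D_0$ the total isotopy is stationary. Near the center of a new block it is the flow of $\pm2\pi y$, which gives the class $\pm c$ in $\pi_1(\operatorname{Sp}(2n))=\Z$. The kernel of $\pi_1(\operatorname{Sp}(2n))\to\pi_1(\Fr(M))$ is $c_1(\pi_2(M))=N\Z$. Since $N$ divides $c$, condition (2) holds.

The set $\Omega$ consists of the interiors of $M_\pm$ joined by a tube, with finitely many points and balls removed. It is simply connected. Since $n-N\ge3$, the map $H_2(M_-)\to H_2(M)$ is an isomorphism, so $\pi_2(\Omega)\to\pi_2(M)$ is onto. This gives (3).

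It remains to add up the homology. By Lemma \ref{lem:link}, a summand $\Z/q\subset H_k(M)$ with $k<n-N$ gives a block in $M_-$ with homology $\Z/q$ in degree $k+2c$. It also gives a block in $M_+$ with homology $\Z/q$ in degree $2n-1-k-2c$. These degrees are the representatives of $k$ and $2n-1-k$ in the window. Since $\Tors H_k(M)\cong\Tors H_{2n-1-k}(M)$, the new blocks account for all the torsion outside the window. Together with \eqref{eq:middle}, this proves the theorem.\qed

\section{Merging}\label{sec:merge}

In this section $n\ge3$. A symplectic embedding of a neighborhood of a segment of the $t$-axis carries the standard frame to a path of symplectic frames. We call it the \emph{frame path} of the embedding. The \emph{area} of a homotopy of frame paths is the symplectic area of its projection.

\subsection{Moving arcs}

The following lemma is a variant of \cite[Lemma 2.7]{JY}. We also need the case of a free endpoint, so we give the proof.

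\begin{lemma}\label{lem:arc}
Let $I$ be a segment of the $t$-axis. Let $e_0,e_1$ be symplectic embeddings of a neighborhood of $I$ into a symplectic $2n$-manifold $U$ that agree near a nonempty subset $\Delta\subset\partial I$. If $\Delta=\partial I$, assume that their frame paths are homotopic relative to $\partial I$ with area zero. Let $T\subset U$ be a closed subset of a finite union of arcs that meets $e_0(I)\cup e_1(I)$ only in $e_0(\Delta)$. Then there is a Hamiltonian with compact support in $U\setminus T$ whose time-one map $\psi$ satisfies $\psi e_0=e_1$ near $I$.
\end{lemma}

\begin{proof}
If $\Delta$ is one point, the frame paths are automatically homotopic relative to $\Delta$. In both cases, make the homotopy stationary near $\Delta$ and near the times $\tau=0,1$. By general position, its projection is a family of embedded arcs that meet $T$ only at $\Delta$.

If $\Delta=\partial I$, let $S(\tau)$ be the area swept up to time $\tau$. It vanishes near $\tau=0,1$. Choose a small ball around an interior point of the stationary part, which misses $T$ and the rest of the arcs. Inside it, replace the arc by the graph
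\[
u_1=\alpha_1(\tau)x_1(t),\qquad u_2=\alpha_2(\tau)x_2(t),
\]
where $u_1,u_2$ are conjugate coordinates. Take $x_1,x_2$ compactly supported and $C^0$-small, with $\int x_1\,dx_2$ large. Take $\alpha_1$ to be a cutoff equal to $1$ on the support of $S$, and $\alpha_2=\pm S/\int x_1\,dx_2$. With the right sign, the swept area becomes zero for every $\tau$.

The first column map $\operatorname{Sp}(2n)\to\R^{2n}\setminus\{0\}$ is a fibration with $2$-connected base. So we can adjust the frames, without changing those already prescribed, so that the first vector is the velocity of the arc. The symplectic neighborhood theorem with parameters now gives symplectic embeddings $e_\tau$ of a neighborhood of $I$ that join $e_0$ to $e_1$ and are stationary near $\Delta$.

Near $e_\tau(I)$, the vector field $(\partial_\tau e_\tau)\circ e_\tau^{-1}$ has a Hamiltonian, which is constant near each point of $e_0(\Delta)$. If there are two such points, the constants differ by the derivative of the swept area, so they agree. Normalize the constant to be zero, and cut the Hamiltonian off outside a thin neighborhood of $e_\tau(I)$.
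\end{proof}

\subsection{Tunnels}

Let $\phi$ be prepared, and assign one incoming port of $D_0$ to each $D_i$ with $i\ge1$. In the two ports belonging to $i$, the functions generating $\phi$ are $\rho_i(t)s$ and $\rho_0(1-t)s$, up to constants. Choose a function $a(t)$ with these germs at $0$ and $1$ that is positive on $(0,1)$ and zero elsewhere. Let $\Phi$ be the time-one map of $a(t)s$. It preserves the segment $J=[0,1]\times\{0\}$ and moves its interior points to the right.

\begin{defn}
A \emph{tunnel} from $D_i$ to $D_0$ is a symplectic embedding $e$ of a neighborhood of $J$ into $M$ that agrees with the two ports near $\partial J$, maps the interior of $J$ into $\Omega$, and satisfies $\phi e=e\Phi$ near $J$.
\end{defn}

\begin{prop}\label{prop:tunnel}
Suppose that $\omega(\ker c_1)$ is dense. Then $\phi$ can be modified, without changing its fixed set or its germ along that set, so that there are disjoint tunnels from $D_1,\dots,D_l$ to $D_0$.
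\end{prop}

\begin{proof}
We replace $\phi$ finitely many times by $\phi\psi$, where $\psi$ is generated by a Hamiltonian whose differential has compact support in $\Omega$. Such a change keeps $\phi$ prepared as long as it creates no fixed points. It creates none in the following two cases.
\begin{itemize}
\item The differential is supported in a given compact subset of $\Omega$ and is sufficiently small.
\item The Hamiltonian is supported in an open set $U$ with $\phi(U)\cap U=\emptyset$.
\end{itemize}

Suppose that the tunnels from $D_1,\dots,D_{i-1}$ have been built. Since $\Omega$ is connected, the symplectic neighborhood theorem gives an embedding $e$ with all the properties of a tunnel from $D_i$, except that $\phi e=e\Phi$ holds only near $\partial J$. We take $\Gamma=e(J)$ disjoint from the earlier tunnels. Call $\phi$ \emph{balanced} if the frame paths of $e$ and $\phi e$ are homotopic in $\Fr(M)$, relative to the endpoints, with area zero.

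\smallskip\noindent\emph{Step 1: making $\phi$ balanced.} The isotopy $\phi_\tau$ carries the frame path of $e$ to that of $\phi e$. The two end frames trace contractible loops, by Definition \ref{defn:prepared}(2). So the paths are homotopic relative to the endpoints. The image of $\pi_2(\Fr(M))$ in $\pi_2(M)$ is $\ker c_1$. Hence the areas of such homotopies form a coset of $\omega(\ker c_1)$, and there is one with arbitrarily small area $\alpha$.

Suppose that $\psi$ is generated by a Hamiltonian $F_\tau$ that is locally constant near the ends of $\Gamma$. Its isotopy gives a homotopy from $\phi e$ to $\phi\psi e$ of area
\begin{equation}\label{eq:flux}
\pm\int_0^1\big(F_\tau(e(1))-F_\tau(e(0))\big)\,d\tau .
\end{equation}
Fix in advance a cutoff $\chi$ that equals $1$ near $D_i$ and is supported in a small neighborhood of $D_i$. Taking $F=\pm\alpha\chi$ makes $\phi$ balanced. By \eqref{eq:flux}, it stays balanced under all later changes, because their Hamiltonians have compact support in $\Omega$.

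\smallskip\noindent\emph{Step 2: subdividing the arc.} Identify a neighborhood of $J$ with its image under $e$. Choose $0<t_0<\dots<t_m<1$ such that $\phi=\Phi$ near the parts $[0,t_0]$ and $[t_m,1]$ of $\Gamma$, and such that each $I_j=[t_{j-1},t_j]$ is disjoint from $\Phi(I_j)$. We arrange $\phi=\Phi$ near $I_1,\dots,I_m$ in turn.

At stage $j$, write $I=I_j$. Let $T$ be the union of $[0,t_{j-1}]$, $[t_m,1]$ and the core arcs of the earlier tunnels. Put $I'=\phi^{-1}\Phi(I)\subset\Omega$. Let $\Delta=\{t_{j-1}\}$ if $j<m$, and $\Delta=\partial I$ if $j=m$. We seek $\psi$ that equals $\phi^{-1}\Phi$ near $I$ and the identity near $T$.

The germ $\phi^{-1}\Phi$ is the identity near $\Delta$. Moreover, $I'$ meets $T$ only in $\Delta$, because $\phi=\Phi$ on $T\cap\Gamma$ and the earlier core arcs are invariant.

\smallskip\noindent\emph{Step 3: displacing $I\cup I'$.} We have $\phi(I')\cap I=\Phi(I)\cap I=\emptyset$. So $I\cup I'$ is disjoint from its image under $\phi$ as soon as
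\begin{equation}\label{eq:disjoint}
\phi(I)\cap I=\emptyset,\qquad\phi(\Phi(I))\cap\Phi(I)=\emptyset,\qquad\phi^2(I)\cap\Phi(I)=\emptyset .
\end{equation}
Each condition says that $\phi^b$, with $b=1$ or $2$, maps one arc off another. All three hold with $\Phi$ in place of $\phi$. So if a point $x$ violates one of them, then one of the points $x,\dots,\phi^{b-1}(x)$ lies outside $T$. These points are distinct and lie in $\Omega$. A Hamiltonian perturbation near the one outside $T$ therefore moves $\phi^b(x)$ in any chosen direction.

Since $1+1<2n$, parametric transversality gives an arbitrarily small perturbation of $\phi$, supported in a fixed compact subset of $\Omega\setminus T$, after which \eqref{eq:disjoint} holds.

\smallskip\noindent\emph{Step 4: moving the arc.} If $j<m$, let $U\subset\Omega$ be a neighborhood of $I\cup I'$ with $\phi(U)\cap U=\emptyset$.

Let $j=m$. The flow of $a(t)s$ gives a homotopy of area zero between the frame paths of $e$ and $e\Phi$, relative to the endpoints. As $\phi$ is balanced, the frame paths of $e$ and $\phi^{-1}e\Phi$ are also homotopic with area zero. They agree outside $I$, so the same is true of their restrictions to $I$. Since $\pi_2(M,\Omega)=0$, the homotopy can be deformed into $\Fr(\Omega)$.

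Its projection is a disc $\Sigma\colon D^2\to\Omega$ with boundary $I\cup I'$. Suppose that $\phi(\Sigma(x))=\Sigma(x')$. Then $x\ne x'$, because $\phi$ has no fixed points in $\Omega$. By Step 3, the points $x$ and $x'$ are not both on the boundary. Since $2+2<2n$, a generic perturbation of $\Sigma$ relative to its boundary removes all such pairs. Let $U\subset\Omega$ be a neighborhood of the perturbed disc with $\phi(U)\cap U=\emptyset$.

In both cases, Lemma \ref{lem:arc} applies in $U$ to $e_0=e$ and $e_1=\phi^{-1}e\Phi$. The resulting map $\phi\psi$ equals $\Phi$ near $I$ and $\phi$ near $T$, and it has no new fixed points. After stage $m$, the embedding $e$ is a tunnel.
\end{proof}

\subsection{Proof of Theorem \ref{thm:merge}}

Apply Proposition \ref{prop:tunnel}, and let $K$ be the union of the blocks and the core arcs of the tunnels. Define $h$ near $K$ to be $0$ on the blocks, $\rho_i(r)\gamma_i$ on their collars, and $a(t)s$ in each tunnel. These formulas agree in the ports. The set $K$ is invariant under the flow of $h$. We have $\phi=\phi^1_h$ on a compact neighborhood $O$ of $K$ that contains no fixed points outside the blocks.

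\smallskip\noindent\emph{Step 1: stopping the flow in the tunnels.} Let $\eta>0$ be small. Let $b\colon[0,\infty)\to[0,1]$ be nondecreasing, zero exactly on $[0,\eta]$, and equal to $1$ on $[2\eta,\infty)$. Put $\tilde h=b(|v|)a(t)s$ in the tubes $\{0\le t\le1,\ |v|\le2\eta\}$, and $\tilde h=h$ elsewhere. The smooth function $\tilde h$ vanishes on
\[
\widehat D=D_0\cup\dots\cup D_l\cup\bigcup_{\rm tunnels}\{0\le t\le1,\ |v|\le\eta\}.
\]
All its derivatives vanish there too, because $\widehat D$ is the closure of its interior.

The only $1$-periodic orbits of $\tilde h$ that start in $O$ are the points of $\widehat D$. Indeed, an orbit that misses the tubes is an orbit of $h$, hence a point of a block. An orbit that meets a tube stays in the tunnel chart, since $\eta$ is small. Along it,
\begin{equation}\label{eq:lyap}
\dot t=\partial_s\tilde h=a(t)\Big(b(|v|)+\frac{s^2}{|v|}b'(|v|)\Big)\ \ge\ a(t)b(|v|)\ \ge\ 0 .
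\end{equation}
Periodicity forces $ab=0$ along the orbit, so it is a point of $\widehat D$.

\smallskip\noindent\emph{Step 2: a Morse function near $\widehat D$.} Put $\Theta=e^r\gamma_i$ on the collars and $\Theta=\kappa(t)s$ in the tunnels. Here $\kappa>0$, with $\kappa=e^t$ near $0$ and $\kappa=e^{1-t}$ near $1$. These formulas agree in the ports and have no critical points.

Let $D\subset\operatorname{int}\widehat D$ be obtained by shrinking each block to $\{r\le-\eta\}$, adding the tubes $\{-\eta\le t\le1+\eta,\ |v|\le\eta/2\}$, and rounding the corners. Near $\partial D$, let $Y$ be $\partial_r$ along the blocks, $v\cdot\partial_v$ along the tubes, and a convex combination of the two near the corners. Then $Y$ points out of $D$, and $Y\Theta=\Theta$. So near $\partial D$ the function $\Theta$ has the form required in Lemma \ref{lem:resolve}.

The domain $D$ is a boundary connected sum of the $D_i$. The subsets $P^\pm=\{\pm\Theta\ge0\}$ of $\partial D$ are boundary connected sums of the $P^\pm_i$, since they meet the side of each tube in a hemisphere times an interval. Hence $D$ and $P^\pm$ are simply connected, and
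\[
H_*(D,P^-)\cong\bigoplus_iH_*[D_i].
\]
By Lemma \ref{lem:resolve}, we can redefine $\Theta$ inside $D$ so that it becomes a Morse function on a neighborhood of $\widehat D$. It has exactly $\mu(\bigoplus_iH_*[D_i])$ critical points, all in the interior of $D$.

\smallskip\noindent\emph{Step 3: perturbing.} Let $\chi$ be a cutoff that equals $1$ near $\widehat D$ and is supported close to $\widehat D$. Replace $h$ by
\[
h_\delta=\tilde h+\delta\chi\Theta,\qquad\delta>0 .
\]
This is allowed because $\eta$ is small. We determine the fixed points in $O$ when $\delta$ is small.

As $\delta\to0$, the $1$-periodic orbits of $h_\delta$ that start in $O$ subconverge to $1$-periodic orbits of $\tilde h$. By Step 1 these are points of $\widehat D$, where the Hessian of $\tilde h$ vanishes. By the slow orbit estimate, for small $\delta$ the orbits are therefore critical points of $\tilde h+\delta\Theta$ close to $\widehat D$.

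There are no such critical points outside $\widehat D$. In a tunnel chart, \eqref{eq:lyap} gives $\partial_s(\tilde h+\delta\Theta)\ge\delta\kappa>0$. In the rest of the collars the function is $(\rho_i(r)+\delta e^r)\gamma_i$. Its first factor is positive with positive derivative, and $0$ is a regular value of $\gamma_i$.

On $\widehat D$, the critical points are those of $\Theta$. Near each of them $h_\delta=\delta\Theta$, so they are nondegenerate fixed points for small $\delta$. The $\nu$ fixed points outside $O$ are unchanged.\qed

\appendix

\section{Examples}\label{app}

\subsection{An example for Theorem \ref{thm:A}}\label{app:A5}

By \cite{Gompf}, there is a closed symplectic $4$-manifold $X$ with $\pi_1(X)=A_5\cong\operatorname{SL}_2(\F_4)$. After a blow-up it has $N=1$. Its homology is torsion free, because $H_1(X)=0$.

Let $V$ be the natural module $\F_4^2$, viewed over $\F_2$. It is self-dual, it has no invariants, and $H^1(A_5;V)\cong\F_4$. By duality and the Euler characteristic, the numbers $\dim H_k(X;V)/\dim V$ for $k=0,\dots,4$ are $0,\frac12,b_2(X)+3,\frac12,0$. So
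\[
(q_0,q_1,q_2,q_3)=(-1,\tfrac32,\tfrac32,-1).
\]
For $M=X\times\CP^a$, the K\"unneth formula gives $\sigma^{(2)}_0,\sigma^{(2)}_1\ge\lceil(a+1)/2\rceil$. Thus $\BX(M,\omega)=b(M)$, while Theorem \ref{thm:A} gives at least $b(M)+4\lceil(a+1)/2\rceil$.

\subsection{Proof of Corollary \ref{cor:eight}}

For each prime $p$ there is a smooth projective surface $Z_p$ with fundamental group $\Z/p$ \cite{Serre}. Artin--Mumford \cite{AM} constructed a smooth projective unirational threefold $A$ with $\Tors H_2(A)\ne0$. Being unirational, it is simply connected and has $h^{2,0}=0$.

Choose a prime $p$ that does not divide the order of $\Tors H_*(A)$. Let $Y$ be the blow-up of $\CP^5$ along $a$ disjoint copies of $Z_p$. Then $H_2(Y)$ is free and $H_3(Y)\cong(\Z/p)^a$. Let $X\subset A\times Y$ be a smooth intersection of hyperplane sections of complex dimension $4$. Let $M$ be the blow-up of $X$ along a smooth intersection of two more hyperplane sections.

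The center of this last blow-up is a simply connected surface, so it adds no torsion. A fiber of the exceptional divisor has Chern number $1$, so $N=1$. By the Lefschetz theorem and duality, $M$ is simply connected with $b_2\ge3$ and $h^{2,0}=0$, and
\[
\Tors H_2(M)\cong\Tors H_2(A),\qquad\Tors H_4(M)\cong\Tors H_3(A)\oplus(\Z/p)^a .
\]
For large $a$, the groups $\Tors H_4(M)$ and $\Tors H_{\rm even}(M)$ both need exactly $a$ generators, although $\Tors H_2(M)\neq0$. Hence $\BX<\mu(H_*(M))$, and the right side is a lower bound for Morse functions. Theorem \ref{thm:B} applies to a generic K\"ahler class.\qed

\subsection{Proof of Theorem \ref{thm:C}(2)}

Say that a connected projective manifold $X$ has \emph{type} $(p,d)$ if the following hold.
\begin{itemize}
\item $H^{\rm odd}(X;\Q)=0$, and $\Tors H^*(X)$ is a nonzero $p$-group.
\item $H^{\rm odd}(X;\F_p)$ is generated from degrees $d$ and $d+2$ by multiplication with divisor classes.
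\end{itemize}
The surface $Z_p$ has type $(p,1)$.

Given $X$ of type $(p,d)$, choose very ample line bundles whose classes generate its N\'eron--Severi group. Use them to embed $X$, with codimension at least two, in a product of projective spaces. The blow-up along $X$ has type $(p,d+2)$. Indeed, by the blow-up formula its torsion is a sum of shifted copies of that of $X$. Its odd cohomology is spanned by the classes $[E]^j\cup\iota_*\pi^*x$ with $x\in H^{\rm odd}(X;\F_p)$. Here $\iota$ is the inclusion of the exceptional divisor $E$, and $\pi\colon E\to X$ is the projection. Every divisor class of $X$ extends to the ambient space, so the projection formula gives the claim.

Fix distinct odd primes $p_1,\dots,p_m$, and put $N=2m$. Choose $X_j$ of type $(p_j,4j-3)$. Embed all of them as above in $(\CP^a)^e$, where $a$ and $e$ are odd, $e\ge3$, and $a>2\max_j\dim_\C X_j$. General translates of the $X_j$ are pairwise disjoint. Blow up a positive number of translates of each $X_j$, chosen so that the number of cyclic $p_j$-primary summands in homology is the same for all $j$.

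Let $Y$ be the product of this blow-up with $\CP^{N-1}$. Its complex dimension $n$ is even. It is simply connected, its odd rational cohomology vanishes, and its torsion involves only the primes $p_j$. Let $t$ be the common number of cyclic $p_j$-primary summands in $H_*(Y)$. By duality and the K\"unneth formula, each residue modulo $2N$ contains $t/2N$ of them. The module $H^{\rm odd}(Y;\F_{p_j})$ is generated over the even cohomology in degrees $4j-1$ and $4j+1$.

We use two facts about a cyclic covering of degree $d$ of a projective manifold of dimension $n\ge2$, branched along a smooth member of $|\mathcal L^d|$ with $\mathcal L$ very ample.
\begin{itemize}
\item The covering map is an isomorphism on homotopy and integral homology in degrees below $n$ \cite{Cornalba}.
\item If $d$ is large enough in terms of $n$ and the branch divisor is general, then the covering is Kobayashi hyperbolic \cite{BD}. In particular, it contains no rational curves.
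\end{itemize}

Let $Y'\to Y$ be such a hyperbolic covering, with $d$ a power of $2$. The group $H^2(Y')\cong H^2(Y)$ has rank at least $3$ and consists of divisor classes. So there is a primitive ample class $\xi$ such that $\mathcal L=N\xi-K_{Y'}$ is very ample. For example, take $\xi=k\xi_0+\xi_1$ with $k$ large, where $\xi_0$ is ample and $\xi_0,\xi_1$ belong to a basis.

Let $M\to Y'$ be the double covering branched along a smooth member of $|\mathcal L^2|$. Then $M$ is simply connected, has $b_2\ge3$, and contains no rational curves. Its canonical class is the pullback of $N\xi$. So it is ample, and the minimal Chern number of $M$ is $N$. Choose a K\"ahler form $\omega$ in the class $-c_1(M)$.

By the first fact and duality, $M$ and $Y$ have isomorphic torsion in every degree. As $n$ is even, $H^{\rm odd}(M;\Q)=0$. Therefore
\[
\BX(M,\omega)=b(M)+2t=\dim H_*(M;\F_{p_j})\qquad\text{for all }j .
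\]
The degree of $M\to Y$ is a power of $2$, so $H^{\rm odd}(Y;\F_{p_j})\to H^{\rm odd}(M;\F_{p_j})$ is injective. Both spaces have dimension $t$, so it is bijective. Hence
\[
\emptyset\ne S_{p_j}\subset\{4j-1,\,4j+1\}\subset\Z/4m .
\]
These sets are pairwise disjoint, and Theorem \ref{thm:C}(1) applies.\qed

\end{document}
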